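\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\def\IR{{\mathbb R}}
\def\IQ{{\mathbb Q}}
\def\IT{{\mathbb T}}
\def\IZ{{\mathbb Z}}
\def\cA{{\cal A}}
\def\cC{{\cal C}}
\def\cG{{\cal G}}
\def\cV{{\cal V}}
\def\ve{\varepsilon}
\def\ov{\overline}
\def\capa{{\rm cap}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf FRAGMENTATION OF DISCRETE CYLINDERS BY RANDOM WALK\\ AND THE VACANT SET AT THE DISCONNECTION TIME}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We describe the large components of the vacant set of simple random walk on $(\IZ/N\IZ)^d\times\IZ$, $d\ge2$, simultaneously at all times of order $N^{2d}$. The rescaled volumes of the finite components converge to masses carried by the intervals on which a Brownian local time stays below the critical level $u_*$ of random interlacements. We also address a question of Sznitman on the local picture at the disconnection time. Disconnection takes place where the local time is maximal, at a height with an explicit limit law. Around the disconnection point the picture is that of the critical vacant set at every scale between $(\log N)^{1/(d-1)}$ and $N^d$. At the point itself every limit picture is singular with respect to all vacant sets of random interlacements.
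\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Sznitman showed in \cite{S} that simple random walk on a discrete cylinder, stopped at an essentially deterministic time, leaves near given points the trace of random interlacements, at levels determined by a Brownian local time. His motivation was the disconnection problem of \cite{DS}, and he asked in Remark 4.3 of \cite{S} what one sees at the disconnection time, in particular near the site where disconnection occurs. This article studies that question, and the way in which the vacant set breaks into pieces afterwards.

We begin with the model. For $d\ge2$ let $E=\IT\times\IZ$, with $\IT=(\IZ/N\IZ)^d$. Under $P$, the process $X_n=(Y_n,Z_n)$ is simple random walk on $E$, started uniformly on $\IT\times\{0\}$. We write
\begin{equation}\label{0.1}
\cV_n=E\setminus X_{[0,n]},\qquad u_n(z)=N^{-d}\sum_{0\le m<n}1\{Z_m=z\}.
\end{equation}
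The local picture $\omega_{x,n}\in\{0,1\}^{\IZ^{d+1}}$ is given by $\omega_{x,n}(y)=1\{x+y\in\cV_n\}$, where $y$ is projected on $E$. The disconnection time $T_N$ is the first $n$ for which $\cV_n$ has two infinite components.

Let $\IQ_u$ be the law of the vacant set of random interlacements at level $u$ on $\IZ^{d+1}$, see \cite{S10}. It gives a finite set $K$ probability $e^{-u\,\capa(K)}$ to be vacant. Let $\theta(u)$ be the $\IQ_u$-probability that the origin lies in an infinite vacant component. The critical level $u_*=\sup\{u;\,\theta(u)>0\}$ lies in $(0,\infty)$, by \cite{S10}, \cite{SS}.

Finally let $\beta$ be a Brownian motion with variance $1/(d+1)$ per unit time, let $U_t(v)$ be its jointly continuous occupation density, and set
\begin{equation}\label{0.2}
\zeta=\inf\{t\ge0;\ \sup\nolimits_vU_t(v)\ge u_*\}.
\end{equation}

\begin{theorem}\label{t1}
Let $x_1,\dots,x_M\in E$ depend on $N$, with mutual distances tending to infinity and heights $z_i$ such that $z_i/N^d\to v_i\in\IR$. Let $\xi_N$ be independent of the walk and uniform on $[-\rho_N,\rho_N]^{d+1}\cap\IZ^{d+1}$, where
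\begin{equation}\label{0.3}
\rho_N/(\log N)^{1/(d-1)}\to\infty,\qquad \rho_N/N^d\to0 .
\end{equation}
Then, as $N\to\infty$, the vector
\begin{equation}\label{0.4}
\Big(\frac{T_N}{N^{2d}},\ \frac{Z_{T_N}}{N^d},\ \omega_{x_1,T_N},\dots,\omega_{x_M,T_N},\ \omega_{X_{T_N}+\xi_N,T_N}\Big)
\end{equation}
converges in law to $(\zeta,\beta_\zeta,\omega_1,\dots,\omega_M,\omega_*)$. Given $\beta$, the last $M+1$ entries are independent, $\omega_i$ has law $\IQ_{U_\zeta(v_i)}$, and $\omega_*$ has law $\IQ_{u_*}$. If $j_1<j_2<\dots$ are the positive zeros of the Bessel function $J_0$, then for $v\ge0$
\begin{equation}\label{0.5}
\lim_NP\big[|Z_{T_N}|>vN^d\big]=\sum_{k\ge1}\frac{32}{j_k^4}\,\exp\Big\{-\frac{(d+1)\,j_k^2\,v}{2u_*}\Big\}.
\end{equation}
Under every limit point of the laws of $\omega_{X_{T_N},T_N}$, the origin almost surely neighbors two distinct infinite vacant components. Such a law is singular with respect to every mixture of the $\IQ_u$.
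\end{theorem}

The convergence of the first entry of (\ref{0.4}) is known. The upper bound is due to Sznitman \cite{S09}, and the matching lower bound to Li, Liu and Wang \cite{LLW}. That they involve the same level rests on the sharpness theorem of Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{DGRST}.

Our second result gives the scaling limit of the fragments. To each bounded component $J$ of the open set $\{v;\,U_t(v)<u_*\}$ attach the mass
\begin{equation}\label{0.6}
m(J)=\int_J\theta(U_t(v))\,dv .
\end{equation}
Let $m_1(t)\ge m_2(t)\ge\dots$ be these masses, and $V_1^N(t)\ge V_2^N(t)\ge\dots$ the volumes of the finite components of $\cV_{[tN^{2d}]}$. Finite lists are completed with zeros.

\begin{theorem}\label{t2}
The $\ell^\infty$-valued processes $(N^{-2d}V_k^N(t))_{k\ge1}$, $t>0$, converge to $(m_k(t))_{k\ge1}$, $t>0$, in the sense of finite-dimensional distributions.
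\end{theorem}

Both theorems rest on a description of the vacant set which holds at all times at once.

\begin{theorem}\label{t3}
For $0<\delta<u_*$ there is $\kappa=\kappa(d,\delta)$ with the following property. Call a component of $\cV_n$ large if its diameter exceeds $(\log N)^\kappa$. For every $\alpha>0$, with probability tending to $1$, for all $n\le\alpha N^{2d}$:
\begin{itemize}
\item[\rm i)] if $u_n(z)\ge u_*+\delta$, no large component meets $\IT\times\{z\}$;
\item[\rm ii)] if $u_n\le u_*-\delta$ on an interval $I\subseteq\IZ$ with $N\le|I|\le\infty$, exactly one large component $\cC$ meets $\IT\times I$, and when $I$ is finite
\begin{equation}\label{0.7}
\Big|\,N^{-d}\,|\cC\cap(\IT\times I)|-\sum_{z\in I}\theta(u_n(z))\Big|\le\delta\,|I| .
\end{equation}
\end{itemize}
\end{theorem}

These results fall short of a full answer to Sznitman's question: we do not prove that the picture centered exactly at $X_{T_N}$ converges. Nor do we decide whether $\theta(u_*)=0$, which is the central open problem on the critical vacant set. The three theorems hold regardless of the value of $\theta(u_*)$.

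Let us comment on the proofs. The usual couplings of random walk with random interlacements, see \cite{Sdom}, \cite{TW}, \cite{CT}, \cite{LLW}, place the trace between two interlacement sets with slightly different levels. They are suited to monotone events. To locate $X_{T_N}$ one must rule out that two distinct large components meet in a supercritical region. This event is not monotone, and it has to be excluded at every place and time.

We therefore work in boxes of polylogarithmic size. The excursions of the walk through such a box have a joint law bounded by a constant times that of independent interlacement trajectories. An exponential martingale, of the type used for occupation times in \cite{LS}, ties their number to $u_n(z)$ uniformly in $n$. In this way an arbitrary unlikely event for the interlacements is shown to be unlikely for the walk. We apply this to the estimates of \cite{DGRST} and to the local uniqueness theorem of Goswami, Rodriguez and Shulzhenko \cite{GRS}, which are the deep inputs of this work.

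Section 1 collects notation and known results. Section 2 contains the comparison, Proposition \ref{p2.1}. Theorem \ref{t3} is proved in Section 3. Section 4 concerns Brownian local time, and Section 5 proves Theorems \ref{t1} and \ref{t2}.

Positive constants $c,c'$ depend only on $d$ and may change from line to line. Further dependence is displayed.

\section{Some notation and known results}

Distances and diameters refer to the $\ell^\infty$-metric, and $B(x,r)$ is the closed ball. Connectivity is always in the nearest-neighbor sense. We write $H_A$ for the entrance time in $A$, and $\nu_z$ for the uniform law on $\IT\times\{z\}$.

By the invariance principle for local times \cite{B},
\begin{equation}\label{1.1}
\big(N^{-d}Z_{[tN^{2d}]},\ u_{[tN^{2d}]}([vN^d])\big)\quad\mbox{converges in law to}\quad(\beta_t,U_t(v)),
\end{equation}
for the topology of uniform convergence in $v\in\IR$ and $t$ in compact sets.

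We use Theorem 0.1 of \cite{S} in the following form. Let $x_i$ be as in Theorem \ref{t1}, let $K_i\subset\IZ^{d+1}$ be finite, and set
\begin{equation}\label{1.2}
H^N=H_{\bigcup_i(x_i+K_i)},\qquad A^N_n=\sum_i\capa(K_i)\,u_n(z_i).
\end{equation}
If $n/N^{2d}$ converges to a finite limit and $g$ is bounded and continuous, then
\begin{equation}\label{1.3}
E\big[\big(1\{H^N>n\}-e^{-A^N_n}\big)\,g(A^N_n)\big]\longrightarrow0 .
\end{equation}

Next let $B=B(0,r)\subset\IZ^{d+1}$, and let $\ov e$ be its normalized equilibrium measure. We recall from Section 6.5 of \cite{LL} that $\capa(B)$ has order $r^{d-1}$. When $|y|\ge cr$, the walk on $\IZ^{d+1}$ started at $y$ hits $B$ with probability of order $(r/|y|)^{d-1}$, and
\begin{equation}\label{1.4}
P_y^{\IZ^{d+1}}[X_{H_B}=w\,|\,H_B<\infty]\le\big(1+c\sqrt{r/|y|}\,\big)\,\ov e(w),\quad w\in B .
\end{equation}

Let $\eta=(\eta(y))_{y\in B}$ count the visits to the sites of $B$ of a walk on $\IZ^{d+1}$ with initial law $\ov e$. Denote its law by $\pi$, and its average over $B$ by $\ov\eta$. The expected time spent in $B$ from any starting point is at most $cr^2$. The definition of $\ov e$ and Khasminskii's lemma give
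\begin{equation}\label{1.5}
E[\ov\eta]=1/\capa(B),\qquad E[\exp\{c\,r^{d-1}\,\ov\eta\}]\le2 .
\end{equation}
Under $\IQ_u$, the vacant set in $B$ has the law of the zero set of a sum of independent copies of $\eta$, whose number is Poisson with mean $u\,\capa(B)$.

For $m\ge2$ let $F_m$ be the indicator that $0$ is joined by a vacant path to a site at distance $m$. Let $G_m$ be the event that
\begin{itemize}
\item $B(0,m-1)$ contains a connected vacant set of diameter at least $m/10$, and
\item any two connected vacant subsets of $B(0,m)$ of diameter at least $m/10$ are joined by a vacant path in $B(0,2m)$.
\end{itemize}
For $0<\delta<u_*$ there is $\gamma=\gamma(d,\delta)>0$ such that
\begin{equation}\label{1.6}
\sup_{u\ge u_*+\delta}\IQ_u[F_m]+\sup_{u\le u_*-\delta}\IQ_u[G_m^c]\le c(\delta)\,e^{-m^\gamma}.
\end{equation}
The bounds for $F_m$ and for the first part of $G_m$ are Theorem 1.2 of \cite{DGRST}, together with monotonicity in $u$. The bound for the second part of $G_m$, including its uniformity in $u$, is contained in the strong local uniqueness theorem of \cite{GRS}.

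By \cite{T}, there is $\IQ_u$-a.s.\ at most one infinite vacant component, for every $u$, and $\theta$ is continuous on $[0,u_*)$. Dini's theorem then shows that
\begin{equation}\label{1.7}
\IQ_u[F_m]\to\theta(u)\ \mbox{ as $m\to\infty$, uniformly on compact subsets of $[0,u_*)$.}
\end{equation}

Given $F:\{0,1\}^{B(0,m)}\to[0,1]$ and $r\ge2m$, let $\ov F(\omega)$ be the average of $F(\omega(y+\cdot))$ over $y\in B(0,r-m)$. The next lemma is an instance of Poisson concentration, cf.~\cite{W}.

\begin{lemma}\label{l1.1}
For $u\le a$ and $0<\ve\le1$,
\begin{equation}\label{1.8}
\IQ_u\big[\,|\ov F-\IQ_u[F]|>\ve\big]\le2\exp\{-c(a)\,\ve^2\,r^{d-1}\,m^{-2(d+1)}\}.
\end{equation}
\end{lemma}

\begin{proof}
Let the copies of $\eta$ arrive at rate $\capa(B)$ during $[0,u]$, and consider the martingale of conditional expectations of $\ov F$. Adding one copy changes $\ov F$ by at most $h=c\,m^{d+1}\,\ov\eta$, so $h$ also bounds the corresponding jump of the martingale. The exponential formula for compensated jump processes yields
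\[
\log\IQ_u\big[e^{\pm\lambda(\ov F-\IQ_u[F])}\big]\le u\,\capa(B)\,E[e^{\lambda h}-1-\lambda h],\qquad\lambda\ge0 .
\]
For $\lambda=s\,r^{d-1}m^{-(d+1)}$ with $s\le c$, the right-hand side is at most $c(a)\,s^2r^{d-1}$, by (\ref{1.5}). Apply Chebyshev's inequality with $s=c'(a)\,\ve\,m^{-(d+1)}$.
\end{proof}

\section{A comparison which is uniform in time}

In this section we fix $x\in E$ with height $z$, and an integer $r\ge2$ such that
\begin{equation}\label{2.1}
R=r^{6d}\le N/4 .
\end{equation}
We identify $B=B(x,r)$ with $B(0,r)\subset\IZ^{d+1}$. We call $x$ {\it clean} at time $n$ if neither $X_0$ nor $X_n$ lies in $B(x,R)$.

\begin{proposition}\label{p2.1}
Let $a\ge1$, $0<\ve\le1$ and $r\ge c(a)$. Let $\cA_u$, $0\le u\le a+2$, be any events depending on the coordinates in $B(0,r)$, and set $p=\sup_u\IQ_u[\cA_u^c]$. The following holds outside an event of probability at most
\begin{equation}\label{2.2}
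c\,r^{2d}\big(p+\exp\{-c(a,\ve)\,r^{d-1}\}\big).
\end{equation}
For every $n$ such that $x$ is clean at time $n$ and $u_n(z)\le a$, there is $u$ with
\begin{equation}\label{2.3}
|u-u_n(z)|\le\ve\quad\mbox{and}\quad\omega_{x,n}\in\cA_u .
\end{equation}
\end{proposition}

We first compare the occupation of $B$ with that of the level $\IT\times\{z\}$. Let $\mu$ be the uniform law on $B$, and $\ell_n=\sum_{k<n}\mu(X_k)$.

\begin{lemma}\label{l2.2}
For $0<\ve\le1/10$,
\begin{equation}\label{2.4}
P\big[\,|\ell_n-u_n(z)|\ge3\ve\,(1+u_n(z))\ \mbox{for some $n$}\big]\le4\exp\{-c\,\ve^2r^{d-1}\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $S$ be the transition operator of the walk. We first find $\phi$ on $E$ with
\begin{equation}\label{2.5}
\phi-S\phi=\mu-\nu_z,\qquad|\phi|\le c_0\,r^{1-d}.
\end{equation}
Let $\ov\mu$ be the average of $\mu$ over the translations of $\IT$. The two components of the continuous-time walk are independent. The heat kernel bounds on $\IT$ and $\IZ$ therefore give
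\[
|e^{t(S-1)}(\mu-\ov\mu)|\le
\begin{cases}
c\,(r^2+t)^{-(d+1)/2},&t\le N^2,\\
c\,N^{-(d+1)}e^{-c't/N^2},&t\ge N^2.
\end{cases}
\]
The integral $\phi_1$ of $e^{t(S-1)}(\mu-\ov\mu)$ over $t\ge0$ is thus bounded by $c\,r^{1-d}$, and $\phi_1-S\phi_1=\mu-\ov\mu$. The function of the height
\[
\phi_2(z')=\frac{d+1}{N^d}\Big(|z'-z|-\frac1{2r+1}\sum_{|k|\le r}|z'-z-k|\Big)
\]
satisfies $\phi_2-S\phi_2=\ov\mu-\nu_z$ and $|\phi_2|\le c\,rN^{-d}\le c\,r^{1-d}$. Hence $\phi=\phi_1+\phi_2$ fulfills (\ref{2.5}).

Set $\lambda=\ve\,r^{d-1}/c_0$ and $f=1+\lambda\phi$, so that $|f-1|\le\ve$. The process $f(X_n)\prod_{k<n}(f/Sf)(X_k)$ is a positive martingale. Since
\[
\log(f/Sf)\ge1-Sf/f=\lambda(\mu-\nu_z)/f,
\]
it is at least
\[
(1-\ve)\exp\Big\{\lambda\Big(\frac{\ell_n}{1+\ve}-\frac{u_n(z)}{1-\ve}\Big)\Big\}.
\]
By Doob's inequality, $\frac{\ell_n}{1+\ve}-\frac{u_n(z)}{1-\ve}$ ever reaches $\ve$ with probability at most $2e^{-\lambda\ve}$. The choice $f=1-\lambda\phi$ gives the same bound with $\ell_n$ and $u_n(z)$ exchanged. The two bounds imply (\ref{2.4}).
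\end{proof}

Suppose now that $X_0\notin B(x,R)$. An excursion starts when the walk enters $B$, and ends when it next leaves $B(x,R)$. By recurrence there are infinitely many of them. Let $\eta_k$ count the visits of the $k$-th excursion to the sites of $B$.

\begin{lemma}\label{l2.3}
For $r\ge c$, $k\le r^d$ and any starting point outside $B(x,R)$, the law of $(\eta_1,\dots,\eta_k)$ is at most $c\,\pi^{\otimes k}$.
\end{lemma}

\begin{proof}
Decompose the walk at its successive entrances in $B(x,r^{3d})$ and exits from $B(x,R)$. This exhibits the law of $X_{H_B}$ as a mixture of the laws
\[
P_y[X_{H_B}\in\cdot\ |\ B\mbox{ is hit before leaving }B(x,R)],\qquad|y-x|=r^{3d},
\]
which can be computed in $\IZ^{d+1}$. There, given $H_B<\infty$, the conditioning event has probability at least $1-c\,(r^{3d}/R)^{d-1}$. By (\ref{1.4}), the law of $X_{H_B}$ is therefore at most $(1+cr^{-d})\,\ov e$.

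A walk on $\IZ^{d+1}$ which has left $B(0,R)$ never returns to $B$ with probability at least $1-cr^{-d}$, whatever its past. So the law of $\eta_1$ is at most $(1+cr^{-d})\,\pi$. By the strong Markov property the same bound holds for the law of each $\eta_j$ given the earlier ones. Finally $(1+cr^{-d})^k\le c'$.
\end{proof}

\noindent{\it Proof of Proposition \ref{p2.1}.}
Set $k_0=[(a+2)\,\capa(B)]$. For $r\ge c(a)$ we have $(a+1)\,\capa(B)<k_0\le r^d$. Consider the event that for all $0\le k\le k_0$,
\begin{equation}\label{2.6}
\Big|\ov\eta_1+\dots+\ov\eta_k-\frac k{\capa(B)}\Big|\le\frac\ve2\quad\mbox{and}\quad1\{\eta_1+\dots+\eta_k=0\}\in\cA_{k/\capa(B)} .
\end{equation}
Under $\pi^{\otimes k_0}$, the first condition fails for a given $k$ with probability at most $2\exp\{-c(a,\ve)r^{d-1}\}$, by (\ref{1.5}) and Bernstein's inequality. The second fails with probability at most $c\sqrt{k+1}\,p$, because a Poisson variable with mean $k$ equals $k$ with probability at least $c/\sqrt{k+1}$.

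By Lemma \ref{l2.3}, the probability that $X_0\notin B(x,R)$ and (\ref{2.6}) fails has a bound of the form (\ref{2.2}). By Lemma \ref{l2.2}, so does the probability that $|\ell_n-u_n(z)|>\ve/2$ for some $n$ with $u_n(z)\le a$.

Assume that neither event occurs, and let $n$ be as in the statement. As $x$ is clean, the visits to $B$ up to time $n$ are those of $k$ complete excursions, for some $k$. Hence
\[
\ov\eta_1+\dots+\ov\eta_k=\ell_n\le a+1/2 .
\]
The first condition of (\ref{2.6}) at $k_0$ forces $k<k_0$. Then $u=k/\capa(B)$ satisfies (\ref{2.3}). \hfill$\square$

\section{The large components}

\noindent{\it Proof of Theorem \ref{t3}.}
By (\ref{1.1}), the probability that $u_n(z)\le a$ for all $z$ and $n\le\alpha N^{2d}$ is close to $1$ when $a$ and $N$ are large. It thus suffices to work on this event, for fixed $a$. By (\ref{1.1}) again we may also assume that
\begin{equation}\label{3.1}
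|u_n(z)-u_n(z')|\le\delta/4\quad\mbox{for }|z-z'|\le N,\ n\le\alpha N^{2d}.
\end{equation}
Choose $\ve\le\min(1,\delta/4)$ so that $\theta$ oscillates by at most $\delta/4$ on subintervals of $[0,u_*-\delta/2]$ of length $\ve$. With $\gamma=\gamma(d,\delta/2)$ from (\ref{1.6}), which we may take at most $1$, set
\[
m=\lceil(\log N)^{2/\gamma}\rceil,\qquad r=m^{2d+4},\qquad R=r^{6d}.
\]
Fix $\kappa$ such that $20R\le(\log N)^\kappa$ for large $N$. Define
\[
\cA_u=\begin{cases}
G_m\cap\{|\ov{F_m}-\IQ_u[F_m]|\le\ve\},&u\le u_*-\delta/2,\\
\{F_m=0\},&u\ge u_*+\delta/2,
\end{cases}
\]
and let $\cA_u$ be the whole space for the other values of $u$.

By (\ref{1.6}) and (\ref{1.8}), the bound (\ref{2.2}) decays faster than any power of $N$. We sum it over the sites with $|z|\le\alpha N^{2d}+r$. The boxes around the other sites are not visited, and (\ref{2.3}) holds for them with $u=0$. So with probability tending to $1$,
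\begin{equation}\label{3.2}
\mbox{(\ref{2.3}) holds for all $n\le\alpha N^{2d}$ and all $x$ clean at time $n$.}
\end{equation}

The rest of the argument is deterministic. Fix $n\le\alpha N^{2d}$. The sites which are not clean form two balls of radius $R$. If $y$ belongs to a large component, this component contains sites at each distance $0,\dots,10R$ from $y$. The two balls account for at most $4R+2$ of these distances. Therefore
\begin{equation}\label{3.3}
\begin{array}{l}
\mbox{a large component containing $y$ contains a clean site $x\in B(y,10R)$,}\\
\mbox{and $F_m(\omega_{x,n})=1$ at this site.}
\end{array}
\end{equation}

Suppose that $y$ has height $z$ with $u_n(z)\ge u_*+\delta$. By (\ref{3.1}), the level $u$ attached to $x$ by (\ref{3.2}) is at least $u_*+\delta/2$. Hence $F_m(\omega_{x,n})=0$, a contradiction. This proves i).

For ii), let $I'$ be the $10R$-neighborhood of $I$, and $D$ the set of clean sites of $\IT\times I'$. By (\ref{3.1}) and (\ref{3.2}), $\omega_{x,n}\in G_m$ for every $x\in D$. So there is a unique component $\cC(x)$ of $\cV_n$ containing a connected subset of $B(x,m)$ of diameter at least $m/10$. If $x,x'\in D$ are neighbors, then $B(x,m-1)\subseteq B(x',m)$, whence $\cC(x)=\cC(x')$.

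The set $D$ is connected for large $N$. Indeed each of its horizontal sections is $\IT$ with at most two cubes of side $2R+1$ removed, and consecutive sections overlap. Thus $\cC(x)=\cC$ does not depend on $x$. This component comes within distance $m$ of every site of $D$, so it is large and meets $\IT\times I$. Moreover
\begin{equation}\label{3.4}
1\{x\in\cC\}=F_m(\omega_{x,n})\quad\mbox{for }x\in D .
\end{equation}
By (\ref{3.3}) and (\ref{3.4}), every large component meeting $\IT\times I$ equals $\cC$.

Let now $I$ be finite. The sums of $F_m(\omega_{x,n})$ and of $\ov{F_m}(\omega_{x,n})$ over $x\in\IT\times I$ differ by at most $c\,rN^d$. For a clean $x$ at height $z\in I$, (\ref{3.2}), (\ref{1.7}) and the choice of $\ve$ give, for large $N$,
\[
|\ov{F_m}(\omega_{x,n})-\theta(u_n(z))|\le3\delta/4 .
\]
At most $cR^{d+1}$ sites are not clean, and $|I|\ge N$. With (\ref{3.4}) we obtain (\ref{0.7}). \hfill$\square$

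\section{Some auxiliary results on Brownian local time}

The facts below are of a classical nature. See \cite{E} for the Ray--Knight description of local times at the moment when their supremum reaches a given value.

\begin{lemma}\label{l4.1}
Almost surely, $U_\zeta$ takes the value $u_*$ at $\beta_\zeta$ and nowhere else, and $\sup_vU_t(v)>u_*$ for all $t>\zeta$. For fixed $t>0$, almost surely, the set $\{U_t=u_*\}$ has Lebesgue measure zero, and between any two components of $\{U_t<u_*\}$ there is a point where $U_t>u_*$.
\end{lemma}

\begin{proof}
For a non-empty closed interval $J$ let $\sigma_J$ be the first time at which $\max_JU_t=u_*$. If $v\ne\beta_{\sigma_J}$, then $t\mapsto U_t(v)$ is constant near $\sigma_J$. So $\beta_{\sigma_J}$ is the only point of $J$ where $U_{\sigma_J}=u_*$. By the strong Markov property, the local time at this point increases immediately after $\sigma_J$. The choice $J=\IR$ gives the first statement.

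It also follows that $\{\max_JU_t=u_*\}=\{\sigma_J=t\}$ almost surely. If $0\notin J$, then $\sigma_J$ is the sum of the hitting time of $J$ and an independent variable, so it has no atom. Further, $U_t(v)\ne u_*$ almost surely for each $v$. By Fubini's theorem $\{U_t=u_*\}$ has measure zero.

Suppose that $U_t\le u_*$ between two components of $\{U_t<u_*\}$. Then $U_t$ has a local maximum with value $u_*$, almost surely at a point other than $0$. Hence $\max_JU_t=u_*$ for some $J$ with rational endpoints which does not contain $0$. This has probability zero.
\end{proof}

\begin{lemma}\label{l4.2}
For $v\ge0$, the probability that $|\beta_\zeta|>v$ equals the right-hand side of {\rm(\ref{0.5})}. In particular $\beta_\zeta$ has no atom.
\end{lemma}

\begin{proof}
Let $b$ be a standard Brownian motion, and $\tau$ the first time at which the supremum of its local time reaches $1$. By scaling, $\beta_\zeta$ has the law of $\frac{u_*}{d+1}\,b_\tau$.

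Fix $w\ge0$, and let $\tau_s$ be the inverse local time at $w$. Let $s_+$, resp.\ $s_-$, be the infimum of the $s$ such that the local time at time $\tau_s$ has reached $1$ somewhere in $[w,\infty)$, resp.\ in $(-\infty,w]$. The variable $s_+$ depends on the excursions above $w$. The variable $s_-$ depends on the excursions below $w$ and on the path before it hits $w$. So they are independent.

We apply the Ray--Knight theorems, see Chapter XI of \cite{RY}. At time $\tau_s$, the local time above $w$ is a squared Bessel process of dimension $0$ started at $s$. It reaches $1$ with probability $s$, so $s_+$ is uniform on $(0,1)$. In particular $s_+\ne s_-$ almost surely. Hence $b_\tau\ne w$, and $b_\tau>w$ exactly when $s_+<s_-$.

Read downwards from $w$, the local time is a squared Bessel process started at $s$, of dimension $2$ until height $0$ and of dimension $0$ afterwards. Integrating over $s\in(0,1)$ we find
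\[
P[b_\tau>w]=E\big[1-\|W_w\|^2;\ \|W_t\|<1\mbox{ for }t\le w\big],
\]
where $W$ is planar Brownian motion started uniformly in the unit disc, and $\|\cdot\|$ is the Euclidean norm.

For the uniform law on the disc, the function $1$ has spectral measure $\sum_k4j_k^{-2}\,\delta_{j_k^2}$ with respect to the Dirichlet operator $-\Delta$. Also $1-\|\cdot\|^2=4(-\Delta)^{-1}1$. Thus
\[
P[b_\tau>w]=\sum_{k\ge1}16\,j_k^{-4}\,e^{-j_k^2w/2},
\]
and the claim follows by symmetry.
\end{proof}

\section{Denouement}

We realize the walks and $\beta$ on one probability space, so that (\ref{1.1}) holds almost surely. Every subsequence has a further subsequence along which, almost surely, for each integer $j>1/u_*$, the conclusion of Theorem \ref{t3} with $\alpha=j$, $\delta=1/j$ holds for all large $N$. When proving convergence in probability we argue along such a subsequence.

\medskip\noindent{\it Proof of Theorem \ref{t2}.}
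It suffices to prove convergence in probability for fixed $t$. Write $U=U_t$, choose $K>\max_{s\le t}|\beta_s|$, and let $\ve>0$. By Lemma \ref{l4.1}, for small $\delta<u_*/2$ the compact set $\Sigma=\{|U-u_*|\le2\delta\}$ has measure at most $\ve$. For large $N$, at most $2\ve N^{2d}$ sites then have their height in $N^d\,\Sigma$.

The compact set $\{U\le u_*-2\delta\}\cap[-K,K]$ contains $\pm K$. It meets finitely many components $J_1,\dots,J_q$ of $\{U<u_*\}$, and we cover it by non-degenerate compact intervals $J_i'\subset J_i$. By Lemma \ref{l4.1} we can choose $\delta'=1/j\le\delta$ so small that:
\begin{itemize}
\item $U\le u_*-2\delta'$ on each $J_i'$;
\item any two of the $J_i'$ are separated by a point where $U\ge u_*+2\delta'$;
\item $j\ge t$ and $\delta'\sum_i|J_i'|\le\ve$.
\end{itemize}

Apply Theorem \ref{t3} with $\delta'$, at time $[tN^{2d}]$. For large $N$, exactly one large component $\cC_i$ meets $\IT\times N^dJ_i'$. By part i) the $\cC_i$ are distinct, and $\cC_i$ is finite if $J_i$ is bounded. If $J_i$ is unbounded, then $J_i'$ contains $K$ or $-K$, and $\cC_i$ is infinite.

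Every finite component lies at heights in $[-KN^d,KN^d]$. By part i), a site of a large finite component either belongs to some $\cC_i\cap(\IT\times N^dJ_i')$, or has its height in $N^d\,\Sigma$. For bounded $J_i$ we also have $J_i\setminus J_i'\subseteq\Sigma$. So (\ref{0.7}) gives, for large $N$,
\[
\big|N^{-2d}\,|\cC_i|-m(J_i)\big|\le5\ve .
\]
All other finite components have volume at most $2\ve N^{2d}$. All other bounded components of $\{U<u_*\}$ lie in $\Sigma$, and have mass at most $\ve$. Ranking does not increase $\ell^\infty$-distances, and the theorem follows. \hfill$\square$

\medskip
For Theorem \ref{t1} we need a version of (\ref{1.3}) conditional on the whole vertical motion. We keep the notation (\ref{1.2}) and set $A_t=\sum_i\capa(K_i)\,U_t(v_i)$.

\begin{lemma}\label{l5.1}
Jointly with {\rm(\ref{1.1})}, $H^N/N^{2d}$ converges in law in $[0,\infty]$ to a variable $\chi$ such that $P[\chi>t\,|\,\beta]=e^{-A_t}$ for $t\ge0$.
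\end{lemma}

\begin{proof}
Consider a joint limit along a subsequence. By (\ref{1.3}), the tail of $\chi$ is the continuous function $E[e^{-A_t}]$, so $\chi$ has no atom in $[0,\infty)$. Let $(\cG_t)$ be the usual augmentation of the filtration generated by $\beta_t$ and $1\{\chi>t\}$. The increments of $Z$ are independent of the past of $X$. Hence $\beta$ is a Brownian motion for $(\cG_t)$.

Fix $s<t$. After time $[sN^{2d}]$, let the walk make an independent Poisson number of steps with mean $N^3=o(N^{2d})$. The two components of the resulting displacement are independent. The first is asymptotically uniform on $\IT$ in total variation, and the second is $o(N^d)$ in probability.

We may therefore apply the Markov property and (\ref{1.3}), translated vertically, to the next $[(t-s)N^{2d}]$ steps. Since (\ref{1.3}) holds along arbitrary sequences, it is uniform over starting heights in bounded multiples of $N^d$. The inserted steps do not affect the limit, because $\chi$ has no atom and $A$ is continuous. We obtain
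\[
E\big[1\{\chi>s\}\big(1\{\chi>t\}-e^{-(A_t-A_s)}\big)\,g(A_t-A_s)\,\big|\,\cG_s\big]=0
\]
for bounded continuous $g$. Letting $g$ increase to the exponential function shows that $\Lambda_t=1\{\chi>t\}\,e^{A_t}$ is a martingale, with $\Lambda_0=1$.

Let $\Phi$ be a bounded function of $\beta$. Then $\Phi_t=E[\Phi\,|\,\cG_t]$ is a martingale of the Brownian filtration, hence continuous. As $\Lambda$ has finite variation, $\Lambda_t\Phi_t$ is a local martingale. On $[0,t]$ it is dominated by a multiple of $e^{A_t}$, which is integrable. So $E[\Lambda_t\Phi]=E[\Phi]$, and this is the claim.
\end{proof}

\noindent{\it Proof of Theorem \ref{t1}.}
We treat in turn the time, the height, and the three kinds of local pictures.

If $t<\zeta$, Theorem \ref{t3} ii) with $I=\IZ$ shows that $T_N>[tN^{2d}]$ for large $N$. If $t>\zeta$, Lemma \ref{l4.1} and Theorem \ref{t3} i) provide a level which no infinite component meets, so $T_N\le tN^{2d}$. Thus $T_N/N^{2d}\to\zeta$, and
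\begin{equation}\label{5.1}
\sup_z|u_{T_N}(z)-U_\zeta(z/N^d)|\longrightarrow0 .
\end{equation}

The set $\cV_{T_N-1}=\cV_{T_N}\cup\{X_{T_N}\}$ has only one infinite component. Therefore
\begin{equation}\label{5.2}
\mbox{$X_{T_N}$ neighbors both infinite components of $\cV_{T_N}$.}
\end{equation}
So the conclusion of Theorem \ref{t3} ii) fails at time $T_N$ for $I=[Z_{T_N}-N,Z_{T_N}+N]$. For every $\delta>0$ and large $N$, the function $u_{T_N}$ must then exceed $u_*-\delta$ somewhere on $I$. By (\ref{5.1}), $U_\zeta(Z_{T_N}/N^d)\to u_*$. The function $U_\zeta$ is continuous, has compact support, and takes the value $u_*$ only at $\beta_\zeta$. We conclude that
\begin{equation}\label{5.3}
(T_N/N^{2d},\,Z_{T_N}/N^d)\longrightarrow(\zeta,\beta_\zeta)\quad\mbox{in probability.}
\end{equation}
With Lemma \ref{l4.2} this proves (\ref{0.5}).

The limit in (\ref{5.3}) is a function of $\beta$, and $\chi\ne\zeta$ almost surely in Lemma \ref{l5.1}. Hence for bounded continuous $g$,
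\[
E\big[g(T_N/N^{2d},Z_{T_N}/N^d);\,H^N>T_N\big]\longrightarrow E\Big[g(\zeta,\beta_\zeta)\prod_ie^{-U_\zeta(v_i)\,\capa(K_i)}\Big].
\]
The event $\{H^N>T_N\}$ says that $\omega_{x_i,T_N}=1$ on $K_i$ for all $i$. By inclusion and exclusion, this proves the convergence of (\ref{0.4}) without its last entry.

We turn to the last entry. Let $F:\{0,1\}^{B(0,m)}\to[0,1]$, with $m$ fixed. It is enough to show that
\begin{equation}\label{5.4}
E\big[F(\omega_{X_{T_N}+\xi_N,T_N})\,\big|\,X\big]\longrightarrow\IQ_{u_*}[F]\quad\mbox{in probability.}
\end{equation}
By (\ref{0.3}) we can choose $r=r_N\le(\log N)^2$ with $r=o(\rho_N)$ and $r^{d-1}/\log N\to\infty$. Translating $\xi_N$ by an element of $B(0,r)$ changes its law by $o(1)$ in total variation. So with $x=X_{T_N}+\xi_N$, (\ref{5.4}) will follow from
\begin{equation}\label{5.5}
\ov F(\omega_{x,T_N})\longrightarrow\IQ_{u_*}[F]\quad\mbox{in probability.}
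\end{equation}

Apply Proposition \ref{p2.1} with $a=u_*+1$ and $\cA_u=\{|\ov F-\IQ_u[F]|\le\ve\}$. By (\ref{1.8}) and the choice of $r$, the bound (\ref{2.2}) decays faster than any power of $N$. With probability tending to $1$, the conclusion of the proposition thus holds at all sites of height at most $N^{2d}$ in absolute value, and in particular at the random site $x$.

The height $z$ of $x$ satisfies $z/N^d\to\beta_\zeta\ne0$. So $X_0\notin B(x,R)$ with probability tending to $1$. In that case $x$ is clean at the first time $n\ge T_N$ at which $X_n\notin B(x,R)$. By the strong Markov property, $n-T_N$ has mean at most $cR^2$, and the number of visits to $B(x,r)$ between $T_N$ and $n$ has mean at most $cr^2$. Hence, in probability,
\[
u_n(z)\longrightarrow U_\zeta(\beta_\zeta)=u_*,\qquad\ov F(\omega_{x,n})-\ov F(\omega_{x,T_N})\longrightarrow0 .
\]
Now (\ref{2.3}) and the continuity of $u\mapsto\IQ_u[F]$ give (\ref{5.5}), since $\ve$ is arbitrary.

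Finally, consider the event that two neighbors of the origin are joined by vacant paths to distance $m$, but are not joined to each other within $B(0,m)$. It depends on finitely many coordinates. By (\ref{5.2}), $\omega_{X_{T_N},T_N}$ belongs to it as soon as $N>2m+1$. So it has probability $1$ under any limit law, for every $m$. One pair of neighbors serves for infinitely many $m$, and these two sites lie in distinct infinite components. By the uniqueness theorem of \cite{T}, this has probability $0$ under every $\IQ_u$. \hfill$\square$

\begin{remark}\rm
Theorem \ref{t3} ii), applied to half-lines, and (\ref{5.1}) also describe the rest of the cylinder at time $T_N$. For any $\ve>0$, with probability tending to $1$, the only components of more than polylogarithmic diameter that reach beyond the heights $Z_{T_N}\pm\ve N^d$ are the two infinite ones, one on each side. The density of each at height $vN^d$ on its side is $\theta(U_\zeta(v))$, in the sense of (\ref{0.7}).

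The lower bound on $\rho_N$ in (\ref{0.3}) comes from summing over the possible positions of $X_{T_N}$. We expect that $\rho_N\to\infty$ suffices, and that $\omega_{X_{T_N},T_N}$ converges to a critical vacant set conditioned to have two infinite arms. We have not proved either statement. \hfill$\square$
\end{remark}

\end{document}
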